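\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Outb}{\overline{\operatorname{Out}}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}

\begin{document}

\begin{center}
{\boldmath\Large\bf Outer automorphism groups of factors\\[0.5ex] and the range of Connes' $\tau$-invariant}
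\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We prove that every Polish group embeds into $\Aut(M)/\overline{\Inn}(M)$ for some II$_1$ factor $M$. In particular, every Polish group is a quotient of a closed subgroup of the unitary group, which answers a question of Kechris. We also prove that the $\tau$-invariants of factors are exactly the pseudometrizable group topologies on $\R$ that are weaker than the usual one. Both realization results fail for full factors, because their outer automorphism groups embed locally and uniformly into Hilbert space.
\end{abstract}

\section{Introduction}

All factors in this paper have a separable predual. When a factor $M$ is \emph{full}, meaning that $\Inn(M)$ is closed in $\Aut(M)$, the quotient $\Out(M)$ is a Polish group. In \cite{Co74}, Connes pulled back its topology along the modular homomorphism $\R \to \Out(M)$. The resulting topology $\tau(M)$ on $\R$ is an isomorphism invariant of $M$. He realized in this way the topologies $\tau(\mu)$, where $\mu$ is a probability measure on $\R$ and $t_n \to 0$ means that $\widehat{\mu}(t_n) \to 1$. Shlyakhtenko's free Araki-Woods factors give rise to the same topologies \cite{Sh97,Sh99}, and Sasyk, T\"ornquist and Vaes showed in \cite{STV17} that the $\tau(\mu)$ cannot be classified by countable structures. These results do not tell which topologies occur as $\tau$-invariants, nor whether all of them are of the form $\tau(\mu)$.

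Behind this question lies a \emph{realization problem for groups}. For an arbitrary factor $M$, consider the Polish group
$$\Outb(M) = \Aut(M)/\overline{\Inn}(M) \; .$$
One defines $\tau(M)$ by the same pullback (cf.\ \cite{Ho07}), and one may ask which Polish groups occur inside $\Outb(M)$. Compact abelian groups \cite{IPP08}, compact groups \cite{FV08} and finally all second countable locally compact groups \cite{Va24} have been realized as $\Out(M)$ for II$_1$ factors $M$. On the other hand, $\Aut(M)$ is a closed subgroup of the unitary group of $L^2(M)$. So every closed subgroup of $\Outb(M)$ is a quotient of a closed subgroup of $\cU(\ell^2)$. Kechris asked whether \emph{every} Polish group is such a quotient, see \cite{GP03,Pe07}. Gao and Pestov gave a positive answer for abelian groups in \cite{GP03}. To our knowledge, the general case was open.

Our first main result, Theorem \ref{thm.quotient}, answers Kechris' question affirmatively. The difficulty is to lift a small element of a given group $G$ to a unitary that almost fixes a prescribed finite set of vectors. We construct a nonpositively curved cube complex in which every finite piece is joined to its small translates by thin prisms. The prisms provide the lifts, and the hyperplanes of the universal cover provide the Hilbert space, as in \cite{NR97}. The lifts moreover commute asymptotically with the fundamental group of the complex. This allows us to prove in Theorem \ref{thm.universal} that there is a II$_1$ factor $M$ such that $\Outb(M)$ contains every Polish group as a closed subgroup.

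As our second main result, we determine the range of the $\tau$-invariant. By Theorem \ref{thm.tau}, it consists of all pseudometrizable group topologies on $\R$ that are weaker than the usual topology.

Our third main result shows that \emph{fullness is a real restriction}. By Theorem \ref{thm.full}, if $M$ is full, a neighborhood of the identity in $\Out(M)$ embeds uniformly into a Hilbert space. Therefore, no Polish group containing the Banach space $c_0$ is the outer automorphism group of a full factor. In Proposition \ref{prop.examples}, we find a metrizable topology that is a $\tau$-invariant, but not of a full factor. We also find a full factor whose $\tau$-invariant is not of the form $\tau(\mu)$.

We do not characterize the $\tau$-invariants of full factors, and we realize Polish groups as closed subgroups of $\Outb(M)$ rather than as the entire group. The classification problem for free Araki-Woods factors, discussed in \cite{STV17}, is not solved here.

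\section{Polish groups as quotients of groups of unitaries}

Unitary and orthogonal groups carry the strong topology. We repeatedly use that a continuous homomorphism from a dense subgroup of a Polish group $G$ to a Polish group extends continuously to $G$. If the homomorphism is a topological embedding, the extension is an isomorphism of $G$ onto a closed subgroup.

\begin{theorem}\label{thm.quotient}
Every Polish group is isomorphic, as a topological group, with the quotient of a closed subgroup of $\cU(\ell^2)$ by a closed normal subgroup.
\end{theorem}

We deduce the theorem from the following more precise statement, which is also used in the next section.

\begin{proposition}\label{prop.cover}
Let $\Gamma$ be a countable group with a left invariant metric $d$ that defines a group topology. There exist a countable group $\Lambda$, a surjective homomorphism $\pi : \Lambda \to \Gamma$ with kernel $D$, a faithful orthogonal representation $\rho$ of $\Lambda$ on a separable real Hilbert space $\cH_\R$ and a unit vector $\xi \in \cH_\R$ with the following properties.
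\begin{enumerate}
\item For all $w \in \Lambda$, we have $\langle \rho(w)\xi,\xi\rangle \leq \exp(-d(\pi(w),e))$.
\item If $g_n \to e$ in $\Gamma$, there exist $w_n \in \pi^{-1}(g_n)$ such that $\rho(w_n) \to 1$ strongly and such that every $k \in D$ commutes with $w_n$ for all large $n$.
\end{enumerate}
\end{proposition}

Our cube complexes need not be locally finite or finite dimensional. A cube complex is \emph{nonpositively curved} if the link of every vertex is a simplicial flag complex. A subcomplex $Y$ is \emph{locally convex} if, at every vertex of $Y$, the link in $Y$ is a full subcomplex of the ambient link. We need the following facts from \cite{Sa95}. In a connected, simply connected, nonpositively curved cube complex, every hyperplane cuts the vertex set into two halves. A shortest edge path between two vertices crosses each hyperplane that separates them exactly once, and crosses no other hyperplane.

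\begin{proof}[Proof of Proposition \ref{prop.cover}]
{\bf Construction of the complex.} We define countable cube complexes $C_0 \subset C_1 \subset \cdots$, all with vertex set $\Gamma$, such that the following holds.
\begin{enumerate}
\item[(a)] $C_n$ is nonpositively curved, and left translation extends to an action of $\Gamma$ on $C_n$ by cubical automorphisms.
\item[(b)] The edges carry strictly positive, $\Gamma$-invariant lengths. Opposite edges of a square have the same length. An edge between $y$ and $y'$ has length at least $d(y,y')$.
\item[(c)] Every finite subcomplex of $C_n$ lies in a finite locally convex subcomplex.
\end{enumerate}
Let $C_0 = \Gamma$, without edges. To obtain $C_{n+1}$, we attach to $C_n$ one \emph{prism} $Y \times [0,1]$ for every pair $(Y,g)$, where $Y \subset C_n$ is a nonempty finite locally convex subcomplex and $g \in \Gamma \setminus \{e\}$. The attaching maps are $(y,0) \mapsto y$ and $(y,1) \mapsto gy$. All vertical edges of this prism get the length
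$$L(Y,g) = \max\{ d(y,gy) \mid y \text{ is a vertex of } Y \} \; .$$
An element $h \in \Gamma$ acts by sending the prism of $(Y,g)$ to the prism of $(hY,hgh^{-1})$. Since $d$ is left invariant, $L(hY,hgh^{-1}) = L(Y,g)$. The horizontal sides of a new square are an old edge and its translate by $g$. So (b) holds for $C_{n+1}$.

The link of a vertex $v$ in $C_{n+1}$ arises from its link in $C_n$ by attaching cones, each with its own new apex. There is a cone over the link of $v$ in $Y$ whenever $v \in Y$, and a cone over the link of $v$ in $gY$ whenever $v \in gY$. The bases of these cones are full subcomplexes and no two apexes are adjacent. A set of pairwise adjacent vertices of the new link thus contains at most one apex. If it contains one, its other vertices span a simplex of the base of that cone. So the new link is a flag complex and (a) holds. We also see that $C_n$ is locally convex in $C_{n+1}$.

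A finite subcomplex of $C_{n+1}$ lies in the union of a finite subcomplex $Z \subset C_n$ and finitely many prisms $(Y_i,g_i)$. Enlarging $Z$, we may assume that it is locally convex in $C_n$ and contains all $Y_i$ and $g_i Y_i$. At a vertex of $Z$, the link in this union consists of the link in $Z$ and some of the cones, whose bases lie in the link in $Z$. This is a full subcomplex. So (c) holds.

{\bf Construction of the representation.} The complex $C = \bigcup_n C_n$ is nonpositively curved. It is connected, since $C_1$ contains an edge between any two distinct vertices. Let $p : X \to C$ be its universal cover and fix a vertex $x_0$ with $p(x_0) = e$. Let $\Lambda$ be the group of all automorphisms of $X$ that lift the action of an element of $\Gamma$, with the natural surjection $\pi : \Lambda \to \Gamma$. Then $D$ is the group of deck transformations. The group $\Lambda$ acts freely on the countable set of vertices of $X$, so it is countable.

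Lift the edge lengths to $X$. By (b), all edges that cross a hyperplane $H$ have the same length $L(H)$. For vertices $x,x'$, let $\delta(x,x')$ be the sum of the $L(H)$ over all hyperplanes that separate $x$ from $x'$. This is a $\Lambda$-invariant metric. Since $\delta(x,x')$ is the total length of an edge path from $x$ to $x'$, it follows from (b) that
\begin{equation}\label{eq.lip}
\delta(x,x') \geq d(p(x),p(x')) \; .
\end{equation}
Let $(e_H)$ be orthonormal vectors and let $b(x)$ be the sum of the vectors $L(H)^{1/2} e_H$ over the hyperplanes separating $x_0$ from $x$. Then $\delta(x,x') = \|b(x)-b(x')\|^2$. By Schoenberg's theorem, there is a real Hilbert space $\cH_\R$ spanned by unit vectors $\xi_x$ with $\langle \xi_x,\xi_{x'} \rangle = \exp(-\delta(x,x'))$. The formula $\rho(w)\xi_x = \xi_{wx}$ defines a faithful orthogonal representation. Taking $\xi = \xi_{x_0}$, property 1 follows from \eqref{eq.lip}.

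{\bf Construction of the lifts.} Fix a finite set $F$ of vertices of $X$ and a finite subset $D_0 \subset D$. Choose a finite connected subcomplex $F' \subset X$ that contains $F$, $x_0$ and $D_0 x_0$. By (c), $p(F')$ lies in a finite, connected, locally convex subcomplex $Y$ of some $C_m$. Denote by $\widetilde{Y}$ the connected component of $p^{-1}(Y)$ that contains $F'$. Every $k \in D_0$ satisfies $k x_0 \in \widetilde{Y}$ and thus preserves $\widetilde{Y}$.

Let $g \neq e$. The prism of $(Y,g)$ is a homotopy in $C$ from the inclusion of $Y$ to the map $y \mapsto gy$. We lift it to a homotopy $h_t : \widetilde{Y} \to X$ where $h_0$ is the inclusion. Let $w \in \pi^{-1}(g)$ be the element with $w x_0 = h_1(x_0)$. By uniqueness of lifts, we have $w = h_1$ on $\widetilde{Y}$, and $k \circ h_t = h_t \circ k$ for all $k \in D_0$. So every $x \in F$ is joined to $wx$ by an edge of length $L(Y,g)$. Also $kwx_0 = wkx_0$, so that $kw = wk$. We have proved that $g$ has a lift $w$ satisfying
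$$\delta(x,wx) \leq L(Y,g) \;\;\text{for all } x \in F \quad\text{and}\quad kw = wk \;\;\text{for all } k \in D_0 \; .$$
The complex $Y$ only depends on $F$ and $D_0$, and $L(Y,g) \to 0$ when $g \to e$. Given $g_n \to e$, we obtain property 2 by letting $F$ and $D_0$ exhaust the vertex set and $D$ sufficiently slowly, and taking $w_n = e$ whenever $g_n = e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.quotient}]
Let $G$ be a Polish group. Apply Proposition \ref{prop.cover} to a countable dense subgroup $\Gamma$ and a compatible left invariant metric. Denote by $\widetilde{G}$ and $K$ the closures of $\rho(\Lambda)$ and $\rho(D)$ in $O(\cH_\R)$, which is a closed subgroup of $\cU(\ell^2)$. Then $K$ is normal in $\widetilde{G}$. By property 1, the homomorphism $\rho(w) \mapsto \pi(w)$ is continuous, so it induces a continuous homomorphism $\widetilde{G}/K \to G$. By property 2, the homomorphism $\pi(w) \mapsto \rho(w)K$ is continuous on $\Gamma$, so it extends to $G \to \widetilde{G}/K$. These two maps are inverse to each other on dense subgroups, and hence everywhere.
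\end{proof}

\section{Realization of Polish groups by outer automorphisms}

\begin{theorem}\label{thm.universal}
There exists a II$_1$ factor $M$ such that every Polish group is isomorphic with a closed subgroup of $\Outb(M)$.
\end{theorem}

The factor is a crossed product of $L(\mathbb{F}_\infty)$ by a free Bogoljubov action. We set up the construction for general free Araki-Woods factors \cite{Sh97}, since we need it again in Section \ref{sec.tau}.

Let $S$ be a closed, densely defined, antilinear involution on a separable Hilbert space $\cH$, and put $\Delta = S^*S$. Consider the full Fock space $\cF$ of $\cH \ot \ell^2(\N)$, with vacuum vector $\Omega$ and left and right creation operators $\ell$ and $r$. For $\eta \in \cH$, write $\eta_i = \eta \ot e_i$. The free Araki-Woods factor $Q$ is generated by the operators
$$W_i(\eta) = \ell(\eta_i) + \ell((S\eta)_i)^* \qquad (\eta \in \dom S, \; i \in \N) \; .$$
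We have $\cF = L^2(Q)$, and for $\eta \in \dom S^*$, the operators $W_i'(\eta) = r(\eta_i) + r((S^*\eta)_i)^*$ belong to $Q'$. Denote by $O(S)$ the group of unitaries on $\cH$ that commute with $S$. Every $V \in O(S)$ defines an automorphism $\alpha_V$ of $Q$ that preserves the vacuum state and sends $W_i(\eta)$ to $W_i(V\eta)$.

For a countable subgroup $D \subset O(S)$, we define
$$M(S,D) = Q \rtimes D \; ,$$
with canonical unitaries $(u_k)_{k \in D}$ and with the state induced by $\Omega$. If $V \in O(S)$ normalizes $D$, we extend $\alpha_V$ to $M(S,D)$ by $\alpha_V(u_k) = u_{VkV^{-1}}$. Note that $\alpha_k = \Ad u_k$ for $k \in D$, and that the modular group is given by $\sigma_t = \alpha_{\Delta^{it}}$.

The next lemma is a spectral gap argument of the kind used for crossed products in \cite{Jo82}.

\begin{lemma}\label{lem.crossed}
Put $M = M(S,D)$. Let $\eta \in \dom S \cap \dom S^*$ be a unit vector and let $V_n \in O(S)$ normalize $D$.
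\begin{enumerate}
\item $M$ is a factor.
\item If $V_n \to 1$ strongly and every $k \in D$ commutes with $V_n$ for large $n$, then $\alpha_{V_n} \to \id$ in $\Aut(M)$.
\item If $\alpha_{V_n} \to 1$ in $\Outb(M)$, there exist $k_n \in D$ such that $\|k_n V_n \eta - \eta\| \to 0$.
\item If $\inf_{k \in D \setminus \{1\}} \|k\eta - \eta\| > 0$, then $M$ is full.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $x_i = W_i(\eta)$. Let $y_i \in Q$ be the element whose right action on $L^2(Q)$ equals $W_i'(\eta)$, so that $x_i \Omega = \Omega y_i$. For $V \in O(S)$, the right action of $\alpha_V(y_i)$ equals $W_i'(V\eta)$.

For every $\theta \in \cF$ and $a \in \cH$, we have $\sum_i \|\ell(a_i)^*\theta\|^2 \leq \|a\|^2 \|\theta\|^2$, and the same holds for $r$. If $\theta \perp \Omega$, we also have $\langle \ell(a_i)\theta, r(b_i)\theta\rangle = \langle r(b_i)^*\theta, \ell(a_i)^*\theta \rangle$. So for $\theta \perp \Omega$, $c \in \mathbb{C}$, a unit vector $\eta' \in \cH$ and $m \geq 2$, we get
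$$\frac{1}{m}\sum_{i=1}^m \|(\ell(\eta_i) - r(\eta'_i))(c\Omega + \theta)\|^2 \geq |c|^2 \|\eta-\eta'\|^2 + \Bigl(2-\frac{2}{m}\Bigr)\|\theta\|^2 \; ,$$
where $2 - 2/m \geq 1$. Write a vector $\zeta \in L^2(M)$ as $\zeta = \sum_{k \in D} (c_k \Omega + \theta_k) u_k$ with $\theta_k \perp \Omega$. Right multiplication by $\alpha_V(y_i)$ acts on the $k$-th component as $W_i'(kV\eta)$. We apply the inequality above with $\eta' = kV\eta$ and estimate the annihilation operators separately. This gives
\begin{equation}\label{eq.gap}
\begin{split}
\Bigl( \sum_{k \in D} |c_k|^2 \|kV\eta - \eta\|^2 + \|\theta_k\|^2 \Bigr)^{1/2} \leq\; & \Bigl( \frac{1}{m} \sum_{i=1}^m \|x_i \zeta - \zeta \alpha_V(y_i)\|^2 \Bigr)^{1/2} \\ & + \frac{\|S\eta\| + \|S^*\eta\|}{\sqrt{m}} \, \|\zeta\| \; .
\end{split}
\end{equation}

1.\ Let $z$ be central. Apply \eqref{eq.gap} to $\zeta = z\Omega$ and $V = 1$, and let $m \to \infty$. We find that $\theta_k = 0$ and $c_k(k\eta - \eta) = 0$ for all $k$ and all $\eta$. So $z$ is scalar.

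2.\ Convergence in $\Aut(M)$ is equivalent to strong convergence of the canonical implementations on $L^2(M)$. The implementation of $\alpha_V$ sends $\theta u_k$ to $(\cF(V)\theta) u_{VkV^{-1}}$, where $\cF(V)$ is the second quantization of $V \ot 1$. So the statement follows.

3.\ Take $v_n \in \cU(M)$ with $(\Ad v_n) \circ \alpha_{V_n} \to \id$. Applying the implementations to the vectors $\Omega$ and $\Omega y_i = x_i\Omega$, we get
$$\|v_n \Omega - \Omega v_n\| \to 0 \quad\text{and}\quad \|v_n \Omega \, \alpha_{V_n}(y_i) - x_i \Omega v_n\| \to 0 \; .$$
So the unit vectors $\zeta_n = v_n\Omega$ satisfy $\|x_i\zeta_n - \zeta_n \alpha_{V_n}(y_i)\| \to 0$ for every $i$. Denote their components by $c_{n,k}$ and $\theta_{n,k}$. Letting first $n$ and then $m$ tend to infinity in \eqref{eq.gap}, we obtain
\begin{equation}\label{eq.limit}
\sum_k \|\theta_{n,k}\|^2 \to 0 \quad\text{and}\quad \sum_k |c_{n,k}|^2 \|kV_n\eta - \eta\|^2 \to 0 \; .
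\end{equation}
Hence $\sum_k |c_{n,k}|^2 \to 1$, and the required $k_n$ exist.

4.\ If $\Ad v_n \to \id$, then \eqref{eq.limit} with $V_n = 1$ shows that $\|v_n\Omega - c_{n,1}\Omega\| \to 0$. Since also $\|v_n \Omega - \Omega v_n\| \to 0$, the sequence $v_n - c_{n,1}$ tends to zero $*$-strongly. By \cite{Co74}, this means that $M$ is full.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.universal}]
By \cite{Us86}, there is a Polish group $G$ that contains every Polish group as a closed subgroup. Apply Proposition \ref{prop.cover} to a countable dense subgroup $\Gamma \subset G$ and a compatible left invariant metric $d$. Let $S$ be the conjugation on the complexification of $\cH_\R$, and put $M = M(S,\rho(D))$. Since $\Delta = 1$, this is a II$_1$ factor. We have the well defined homomorphism
$$\Theta : \Gamma \to \Outb(M) : \Theta(\pi(w)) = \alpha_{\rho(w)} \; .$$
By property 2 of Proposition \ref{prop.cover} and Lemma \ref{lem.crossed}.2, $\Theta$ is continuous. Conversely, assume that $\Theta(\pi(w_n)) \to 1$. Lemma \ref{lem.crossed}.3 provides $k_n \in D$ with $\rho(k_n w_n)\xi \to \xi$. By property 1, we get $d(\pi(w_n),e) \to 0$. So $\Theta$ is a topological embedding, and it extends to an isomorphism of $G$ onto a closed subgroup.
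\end{proof}

\section{\boldmath Realization of $\tau$-topologies}\label{sec.tau}

For an arbitrary factor $M$, we denote by $\tau(M)$ the topology on $\R$ obtained by pulling back the topology of $\Outb(M)$ along the modular homomorphism.

\begin{theorem}\label{thm.tau}
A topology on $\R$ is the $\tau$-invariant of a factor if and only if it is a pseudometrizable group topology that is weaker than the usual topology. The factor can be chosen as the crossed product of a free Araki-Woods factor by a countable abelian group.
\end{theorem}

We use the following special case of the factors $M(S,D)$. Let $\nu$ be a product of symmetric probability measures on $Z = \R^I$, with $I$ countable. Let $\chi : Z \to \R$ be an odd function with a Gaussian distribution. On $\cH = L^2(Z,\nu)$, define
$$(J\eta)(z) = \overline{\eta(-z)} \quad\text{and}\quad S = J \exp(\chi/2) \; .$$
Then $\Delta = \exp(\chi)$, and the constant function $1$ belongs to $\dom S \cap \dom S^*$. For every odd real function $f$, multiplication by $\exp(if)$ belongs to $O(S)$. Given a countable additive group $A$ of odd real functions, put $M_A = M(S,\exp(iA))$. A sequence of unitary multiplication operators tends to $1$ strongly if and only if the integrals of the corresponding functions tend to $1$. So by Lemma \ref{lem.crossed},
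\begin{equation}\label{eq.tau}
t_n \to 0 \text{ in } \tau(M_A) \quad\Longleftrightarrow\quad \int_Z \exp\bigl(i(t_n\chi + f_n)\bigr) \, d\nu \to 1 \;\text{ for some } f_n \in A \; .
\end{equation}
Our choice of $A$ is modeled on the presentation of abelian Polish groups as quotients of $\ell^1$-type groups in \cite{GP03}.

\begin{proof}[Proof of Theorem \ref{thm.tau}]
The conditions are necessary, because the modular homomorphism is continuous and $\Outb(M)$ is metrizable.

Conversely, let $\tau$ be such a topology. It is given by a translation invariant pseudometric $|t-s|_\tau$, and $|t|_\tau \to 0$ when $t \to 0$. Let $(q_j)_{j \geq 1}$ be a sequence of rational numbers in which every rational number occurs infinitely often. Put $a_j = |q_j|_\tau + 1/j$. Choose $\nu$ such that the coordinates $\chi,z_1,z_2,\ldots$ are independent, $\chi$ is a standard Gaussian variable and $z_j$ is a Cauchy variable with Fourier transform $s \mapsto \exp(-a_j|s|)$.

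Let $A$ be the group generated by the functions $z_j - q_j\chi$. For a finitely supported sequence $k$ of integers, write $q(k) = \sum_j k_j q_j$ and $f_k = \sum_j k_j(z_j - q_j\chi)$. Then
\begin{equation}\label{eq.fourier}
\int_Z \exp\bigl(i(t\chi + f_k)\bigr) \, d\nu = \exp\Bigl( -\frac{1}{2}(t - q(k))^2 - \sum_j |k_j| a_j \Bigr) \; .
\end{equation}
Assume that $t_n \to 0$ in $\tau(M_A)$. By \eqref{eq.tau} and \eqref{eq.fourier}, there are $k^n$ with $t_n - q(k^n) \to 0$ and $\sum_j |k^n_j| a_j \to 0$. Since $|q(k)|_\tau \leq \sum_j |k_j| a_j$, it follows that $|t_n|_\tau \to 0$.

Assume next that $|t_n|_\tau \to 0$. Choose $j_n \geq n$ with $|t_n - q_{j_n}| \leq 1/n$. Then $a_{j_n} \to 0$. Taking $f_n = z_{j_n} - q_{j_n}\chi$ in \eqref{eq.tau}, we find that $t_n \to 0$ in $\tau(M_A)$.

The two first countable group topologies $\tau$ and $\tau(M_A)$ thus have the same null sequences, so they are equal.
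\end{proof}

\section{Non-realization results for full factors}

Let $\mathcal{V}$ be a subset of a Polish group. We call a map $F$ from $\mathcal{V}$ to a Hilbert space a \emph{uniform embedding} if for all sequences $g_n,h_n \in \mathcal{V}$, we have
$$g_n^{-1}h_n \to e \quad\Longleftrightarrow\quad \|F(g_n) - F(h_n)\| \to 0 \; .$$
By \cite{Ra83} (see also \cite{Ka07}), the balls of $c_0$ admit no uniform embedding into a Hilbert space.

\begin{theorem}\label{thm.full}
Let $M$ be a full factor. Then a neighborhood of the identity in $\Out(M)$ embeds uniformly into a Hilbert space. In particular, $\Out(M)$ has no subgroup that is topologically isomorphic with $c_0$.
\end{theorem}

We first reduce the theorem to the II$_1$ case.

\begin{lemma}\label{lem.reduction}
For every full factor $M$, there is a full II$_1$ factor $N$ such that $\Out(M)$ embeds as a topological group into $\Out(N)$.
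\end{lemma}
\begin{proof}
Let $R$ be the free Araki-Woods factor of the regular representation of $\R$. It is full, of type III$_1$, and $\tau(R)$ is the usual topology \cite{Sh99}. Put $P = M \ovt R$. By \cite{HMV19}, $P$ is full and the natural map $\Out(M) \times \Out(R) \to \Out(P)$ is a homeomorphism onto its range. So $P$ is a full III$_1$ factor and $\tau(P)$ is the usual topology. By \cite{Ma19}, the continuous core $\widetilde{P}$ of such a factor is full. Write $\widetilde{P} = N \ovt B(\ell^2)$ with $N$ a full II$_1$ factor. We identify $\Out(N)$ with the closed subgroup of trace preserving classes in $\Out(\widetilde{P})$.

Denote the dual action by $\theta$. By \cite{CT77}, the canonical extension of automorphisms to the core gives a continuous homomorphism $\Psi : \Out(P) \to \Out(N)$. Its kernel is the range of the modular homomorphism. Its range consists of the classes of the trace preserving automorphisms that commute with $\theta$.

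This range is closed, because it contains every trace preserving class that commutes with all $\theta_s$ in $\Out(\widetilde{P})$. Indeed, assume that $\beta\theta_s\beta^{-1} = (\Ad u_s)\theta_s$ for all $s$. We can choose $u$ Borel and, since $H^2(\R,\mathbb{T}) = 0$, we can choose it to be a $\theta$-cocycle. Every $\theta$-cocycle is a coboundary by \cite{CT77}. So an inner perturbation of $\beta$ commutes with $\theta$.

Assume now that $\alpha_n \in \Aut(M)$ and $\Psi(\alpha_n \ot \id) \to 1$. By the open mapping theorem, there are $t_n \in \R$ such that $\alpha_n\sigma^M_{t_n} \ot \sigma^R_{t_n} \to 1$ in $\Out(P)$. Then $\sigma^R_{t_n} \to 1$ in $\Out(R)$, so that $t_n \to 0$. It follows that $\alpha_n \to 1$ in $\Out(M)$. So $\alpha \mapsto \Psi(\alpha \ot \id)$ is a topological embedding.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.full}]
By Lemma \ref{lem.reduction}, we may assume that $M$ is a II$_1$ factor, with trace $\operatorname{tr}$. By \cite[Theorem 2.1]{Co76}, there are unitaries $a_1,\ldots,a_s \in M$ and $\gamma > 0$ such that the quadratic forms
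$$q_\alpha(\zeta) = \frac{1}{4s} \sum_{i=1}^s \|\alpha(a_i)\zeta a_i^* - \zeta\|_2^2 \qquad (\alpha \in \Aut(M), \; \zeta \in L^2(M))$$
satisfy $q_{\id}(\zeta) \geq \gamma \|\zeta - \operatorname{tr}(\zeta)\|_2^2$. We have $q_\alpha(\zeta) = \langle (1-A_\alpha)\zeta,\zeta \rangle$, where
$$A_\alpha \zeta = \frac{1}{2}\zeta + \frac{1}{4s}\sum_{i=1}^s \bigl( \alpha(a_i)\zeta a_i^* + \alpha(a_i)^* \zeta a_i \bigr) \; .$$
Note that $0 \leq A_\alpha \leq 1$ and that $A_\alpha$ preserves the unit ball of $M$. The idea is to use the top eigenvector of $A_\alpha$ to remove the ambiguity caused by inner automorphisms.

{\bf Claim.} There is a $c \in (0,1)$ such that for every $\alpha$, the spectral subspace of $A_\alpha$ for $[1-c,1]$ has dimension at most one.

Let $\zeta$ be a unit vector with $q_\alpha(\zeta) \leq c$. By the Powers-St\o rmer inequality,
$$\| a_i|\zeta|a_i^* - |\zeta| \|_2^2 \leq \|a_i\zeta^*\zeta a_i^* - \zeta^*\zeta\|_1 \leq 2 \|\alpha(a_i)\zeta a_i^* - \zeta\|_2 \; .$$
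So $q_{\id}(|\zeta|) \leq \sqrt{c}$. Choosing $c$ small enough, depending only on $\gamma$, we get $\| |\zeta| - 1\|_2 \leq 1/10$. Then $\|\zeta^*\zeta - 1\|_1 \leq 1/5$, and $\zeta$ lies at distance at most $1/10$ from a unitary. Suppose that the spectral subspace contains orthonormal vectors $\zeta_1,\zeta_2$. Applying the first estimate to the four vectors $(\zeta_1 + i^m\zeta_2)/\sqrt{2}$ and polarizing, we get $\|\zeta_2^*\zeta_1\|_1 \leq 2/5$. Since both vectors are close to unitaries, we also get $\|\zeta_2^*\zeta_1\|_1 \geq 4/5$. This contradiction proves the claim.

{\bf Definition of the embedding.} Assume that $q_\alpha(1) \leq c/2$. Then $\|A_\alpha\| \geq 1-c/2$, and the spectral measure of the vector $1$ gives mass at least $1/2$ to $[1-c,1]$. By the claim, $\|A_\alpha\|$ is a simple eigenvalue and the rest of the spectrum lies in $[0,1-c]$. We normalize the unit eigenvector $\zeta_\alpha$ so that $\operatorname{tr}(\zeta_\alpha) \geq 2^{-1/2}$. Put $\zeta_{\alpha,m} = A_\alpha^m 1 / \|A_\alpha^m 1\|_2$. Then
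\begin{equation}\label{eq.uniform}
\|\zeta_{\alpha,m} - \zeta_\alpha\|_2 \to 0 \;\text{ uniformly in $\alpha$}, \quad\text{and}\quad \|\zeta_{\alpha,m}\| \leq \sqrt{2}\,(1-c/2)^{-m} \; ,
\end{equation}
where the last norm is the operator norm. Choose a $\|\cdot\|_2$-dense sequence $(y_j)$ in the set of positive contractions of $M$ and define
$$F(\alpha) = \bigl( 2^{-j} (\zeta_\alpha^* \alpha(y_j)\zeta_\alpha)^{1/2} \bigr)_{j \geq 1} \in \ell^2(\N) \ot L^2(M) \; .$$
If also $\beta = (\Ad u) \circ \alpha$ satisfies $q_\beta(1) \leq c/2$, then $A_\beta = uA_\alpha u^*$. So $\zeta_\beta$ is a multiple of $u\zeta_\alpha$ and $F(\beta) = F(\alpha)$. We may thus view $F$ as a map on the image $\mathcal{V} \subset \Out(M)$ of the open set $\{\alpha \mid q_\alpha(1) < c/4\}$. We prove that $F$ is a uniform embedding of $\mathcal{V}$.

Assume first that $g_n,h_n \in \mathcal{V}$ and $g_n^{-1}h_n \to 1$. Choose representatives $\alpha_n,\beta_n$ with $q_{\alpha_n}(1) < c/4$ and $\alpha_n^{-1}\beta_n \to \id$. Then $\|\alpha_n(y)-\beta_n(y)\|_2 \to 0$ for all $y \in M$. In particular, $q_{\beta_n}(1) \leq c/2$ for large $n$. For fixed $m$, we get $\|\zeta_{\alpha_n,m} - \zeta_{\beta_n,m}\|_2 \to 0$. By \eqref{eq.uniform}, it follows that
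$$\|\zeta_{\alpha_n}^*\alpha_n(y)\zeta_{\alpha_n} - \zeta_{\beta_n}^*\beta_n(y)\zeta_{\beta_n}\|_1 \to 0 \quad\text{for all } y \in M \; .$$
By the Powers-St\o rmer inequality, $\|F(g_n)-F(h_n)\| \to 0$.

Assume conversely that $\|F(g_n)-F(h_n)\| \to 0$. Choose representatives with $q_{\alpha_n}(1) < c/4$ and $q_{\beta_n}(1) < c/4$, and fix a free ultrafilter $\omega$. The sequences $(\alpha_n)$ and $(\beta_n)$ define automorphisms $\alpha$ and $\beta$ of $M^\omega$. By \eqref{eq.uniform}, the sequences $(\zeta_{\alpha_n})$ and $(\zeta_{\beta_n})$ define unit vectors $\zeta,\zeta' \in L^2(M^\omega)$. The equality
$$\zeta^*\alpha(y)\zeta = \zeta'^*\beta(y)\zeta' \quad\text{in } L^1(M^\omega)$$
holds for all $y_j$, and hence for all $y \in M$. So the formula $\alpha(y)\zeta z \mapsto \beta(y)\zeta' z$, for $y \in M$ and $z \in M^\omega$, defines an isometry between two closed right $M^\omega$-submodules. Extending it by zero, we obtain a nonzero partial isometry $v \in M^\omega$ with $v\alpha(y) = \beta(y)v$ for all $y \in M$.

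The projection $v^*v$ commutes with $\alpha(M)$. Since $M$ is full, $\alpha(M)' \cap M^\omega = \alpha(M' \cap M^\omega)$ is trivial. So $v$ is unitary. Representing $v$ by unitaries $v_n \in M$, we find that $\alpha_n^{-1} \circ (\Ad v_n^*) \circ \beta_n \to \id$ along $\omega$. Since $\omega$ was arbitrary, $g_n^{-1}h_n \to 1$.
\end{proof}

We finally show that the $\tau$-invariants of full factors lie strictly between the topologies $\tau(\mu)$ and the topologies of Theorem \ref{thm.tau}.

\begin{proposition}\label{prop.examples}
\begin{enumerate}
\item There is a sequence of positive numbers $b_n \to 0$ such that the topology given by the metric $\sup_n \operatorname{dist}(b_n(t-s),\Z)$ is the $\tau$-invariant of a factor, but not of any full factor.
\item There is a full factor $M$ such that $\tau(M)$ is not the indiscrete topology, while every $\tau(M)$-continuous unitary representation of $\R$ is trivial. In particular, $\tau(M)$ is not of the form $\tau(\mu)$.
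\end{enumerate}
\end{proposition}
\begin{proof}
1.\ Let $G$ be the Polish group of null sequences in $\R/\Z$, with the supremum metric. We choose rationally independent numbers $b_n$ inductively. By Kronecker's theorem, there is a $T_n \geq 1$ such that the points $(b_1t,\ldots,b_nt)$ with $|t| \leq T_n$ are $1/n$-dense in $(\R/\Z)^n$. We then require that $0 < b_m \leq 1/(nT_n)$ for all $m > n$. The homomorphism $\R \to G : t \mapsto (b_nt)_n$ is continuous and injective, and it has dense range. By Theorem \ref{thm.tau}, the induced topology on $\R$ is a $\tau$-invariant. If it were equal to $\tau(M)$ for a full factor $M$, then $G$ would embed into $\Out(M)$. Small balls of $G$ are isometric with balls of $c_0$, so this contradicts Theorem \ref{thm.full}.

2.\ By \cite{Ba83}, the real Hilbert space $E = \ell^2(\N)$ contains a discrete subgroup $D$ such that $E/D$ has no nontrivial continuous unitary representation. In particular, $E/D$ has no nontrivial character, so the linear span of $D$ is dense.

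For a nonempty open set $O \subset E$, consider the open set of all $x \in E$ such that $\R x$ meets $O + D$. This set is dense. Indeed, if a finite dimensional subspace $E_0$ is spanned by elements of $D$ and meets $O$, then almost every line in $E_0$ is dense in the torus $E_0/(D \cap E_0)$. By Baire's theorem, we can thus fix $x \in E$ such that $\R x + D$ is dense in $E$.

Let $\nu$ be the standard Gaussian measure on $\R^\N$ and denote by $\widehat{y}$ the Gaussian variable associated with $y \in E$. Take $\chi = \widehat{x}$ and $A = \{\widehat{y} \mid y \in D\}$. Note that $\int \exp(i\widehat{y}) \, d\nu = \exp(-\|y\|^2/2)$. Since $D$ is discrete, $M_A$ is full by Lemma \ref{lem.crossed}.4. By \eqref{eq.tau}, $\tau(M_A)$ is the pullback of the topology of $E/D$ along $t \mapsto tx + D$. This homomorphism has dense range and $E/D$ is nontrivial, so $\tau(M_A)$ is not indiscrete. Every $\tau(M_A)$-continuous unitary representation of $\R$ extends to $E/D$ and is therefore trivial.
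\end{proof}

\begin{remark}
By Theorem \ref{thm.full}, the completion of $(\R,\tau(M))$ embeds locally and uniformly into a Hilbert space whenever $M$ is full. We do not know whether this condition characterizes the $\tau$-invariants of full factors. We also do not know whether every Polish group is isomorphic with $\Outb(M)$ for some II$_1$ factor $M$.
\end{remark}

\end{document}
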